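\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\GL{\operatorname{GL}}
\newcommand\St{\operatorname{St}}
\newcommand\diag{\operatorname{diag}}
\newcommand\hgt{\operatorname{ht}}
\newcommand{\pmat}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4\end{pmatrix}}
\newcommand{\smat}[4]{\big(\begin{smallmatrix} #1 & #2 \\ #3 & #4\end{smallmatrix}\big)}
\def\F{\mathbf{F}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\A{\mathbf{A}}
\def\G{\mathcal{G}}
\def\E{\mathcal{E}}
\def\g{\mathfrak{g}}
\def\eps{\varepsilon}

\begin{document}

\title{Periodic twists of $\GL_{n+1}\times \GL_n$ $L$-functions}
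\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n \geq 3$. We show that the Rankin--Selberg coefficients of a pair of level one cusp forms on $\GL_{n+1}$ and $\GL_n$ cancel, with a power saving, against every bounded function of prime period $p$ at the convexity length $p^{n(n+1)/2}$. This follows from a power saving for the second moment of the Dirichlet twists modulo $p$.

We express all the twists at once as a single vector-valued period and amplify it. The off-diagonal terms are matrix coefficients of the Steinberg representation of $\GL_{n+1}(\F_p)$. Using Bessel functions and Kloosterman sheaves, we bound these by $O(p^{-n/2})$, which is small enough to be summed over the characters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n \geq 3$ and put $D := n(n+1)$. Fix unitary cuspidal automorphic representations $\pi$ of $\GL_{n+1}$ and $\tau$ of $\GL_n$ over $\Q$, unramified at all finite places, and write $L(s,\pi\times\tau) = \sum_m \lambda(m)m^{-s}$. We will study the sums
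\[ \sum_m \lambda(m)K(m)V(m/X), \]
where $V$ is a smooth weight and $K$ is periodic modulo a prime $p$. The trivial bound is $O(X)$. The problem of algebraic twists asks for a power saving at the \emph{convexity length} $X = p^{D/2}$ when $K$ is a trace function; see \cite[\S 1]{LM} for a recent formulation. We obtain such a saving for every bounded $K$.

The main theorem is a moment estimate. For a nonprincipal character $\chi$ modulo $p$, write $L(s,\chi) := \sum_m \lambda(m)\chi(m)m^{-s}$. This $L$-function has degree $D$ and conductor $p^D$.

\begin{theorem}\label{main}
There are $\delta = \delta(n) > 0$ and $A = A(\pi,\tau)$ such that, for all primes $p$ and all real $t$,
\[ \sum_{\substack{\chi \bmod p \\ \chi \neq \chi_0}} |L(\tfrac12+it,\chi)|^2 \ll_{\pi,\tau} (1+|t|)^A p^{D/2-2\delta}. \]
\end{theorem}

\begin{corollary}\label{periodic}
Let $V \in C_c^\infty(0,\infty)$, and let $K : \Z/p\Z \to \C$ be any function with $|K| \leq 1$. Then for all $X \geq 1$,
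\[ \sum_m \lambda(m)K(m)V(m/X) \ll_{\pi,\tau,V} X^{1/2}p^{D/4-\delta}. \]
In particular the sum is $O(Xp^{-\delta/2})$ whenever $X \geq p^{D/2-\delta}$.
\end{corollary}

Both statements are unconditional. The convexity bound for a \emph{single} term in Theorem \ref{main} is $p^{D/2+\eps}$, so the whole moment is smaller than that bound, and each twist is subconvex. Some lower bound on $n$ is needed: when $n=1$ and $X=p$, one can choose $K$ to have the same sign as $\overline{\lambda}$.

\vspace*{6pt}
\emph{Previous results.} Fouvry, Kowalski and Michel \cite{FKM} treated trace functions on $\GL_2$. Kowalski, Lin, Michel and Sawin \cite{KLMS} treated $\GL_3$, for $K$ with bounded Fourier transform. The closest result to ours is that of Lin, Michel and Sawin \cite{LMS}, who treated $\GL_3\times\GL_2$ for a class of trace functions. These works give explicit exponents, but we know of no earlier result of this kind for cusp forms in degree greater than $6$. Second moments beyond the large sieve have been obtained for $\GL_3$ in the $t$-aspect; see \cite{DLY}.

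In arbitrary rank, subconvexity is known in the spectral and depth aspects by work of Nelson \cite{N1,N2} and Marshall \cite{Mar}. Hu and Nelson \cite{HN1,HN2} treat twists of square conductor, and in \cite{HN1} they single out prime conductor as requiring new ideas. Our amplification scheme, including the separate treatment of the subgroup $\GL_n$, is the one used in these papers. The device of reading borderline terms as matrix coefficients of a finite group appears in work of Green \cite{Gr} and Pascadi \cite{Pa}. Our finite field calculation rests on the gamma factor formulae of Soudry, Ye and Zelingher \cite{SZ,YZ,Ze}, and the generating function in Section \ref{sec8} is modelled on \cite{Ze}.

\vspace*{6pt}
\emph{Future work.} We make no attempt to optimise $\delta$. The argument saves a factor $p^{n/2-1}$ at the crucial point, so it just misses $n=2$. It does not handle standard $L$-functions, where the corresponding sum over characters is much longer.

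\vspace*{6pt}
\emph{Notation.} Implied constants may depend on $\pi$, $\tau$, $\eps$ and on fixed weight functions. The exponents $C$, $\delta_i$ and $O(1)$ depend only on $n$, whereas $A$ may depend on $\pi,\tau$. The values of $A$, $C$ and $\eps$ may change between lines. We assume that $p$ is large.

Put $\eta := ((n+1)^2+1)^{-1}$. By \cite{LRS}, the Satake parameters of $\pi$ and $\tau$ at a prime $\ell$ have modulus at most $\ell^{1/2-\eta}$.

We write $G = \GL_{n+1}$ and $H = \GL_n$, embedded by $h \mapsto \diag(h,1)$. The centre of $G$ is $Z$, and $[H] := H(\Q)\backslash H(\A)$. The letters $x$ and $y$ denote a column vector and a row vector, and $u(x) := \smat{I}{x}{0}{1}$, $\bar u(y) := \smat{I}{0}{y}{1}$. In any rank, $N$ is the upper unipotent group, $P$ is the stabiliser of the last standard row vector, and $K(p)$ is the principal congruence subgroup of $K_p$, the group of $\Z_p$-points. Notation for the finite groups $G_r := \GL_r(\F_p)$ is set up in Appendix \ref{appA}.

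\section{Outline of the argument}

In Section \ref{sec3} we reduce to smooth sums $S_\chi$ of length close to $p^{D/2}$. By duality, we must bound $\sum_\chi \kappa_\chi S_\chi$ for an arbitrary unit vector $\kappa$.

In Section \ref{sec4} we write this combination as one period $\int_{[H]}\Phi[b]$. Here $\Phi$ is made from $\pi$, and it takes values in the dual of the Steinberg representation $\St_{n+1}$ of $G_{n+1}$, which has dimension $p^{D/2}$. The function $b$ is made from $\tau$ and $\kappa$. The characters $\chi$ occupy mutually orthogonal subspaces $\St_n\otimes\chi$ of $\St_{n+1}$, so $b$ has norm $O(1)$. Cauchy--Schwarz then gives roughly $p^{D/4}$, and any power saving will suffice.

After removing the cusp in Section \ref{sec5}, we amplify in Section \ref{sec6}. This leads to matrix coefficients $\langle \gamma b(h'), b(h)\rangle$, where $\gamma$ is a small integer matrix outside $HZ$. We show that $\gamma$ couples $\St_n\otimes\chi$ to $\St_n\otimes\chi'$ with strength $O(p^{-n/2})$, apart from a small subspace which carries little of the mass of $\tau$. Summing over $\chi$ and $\chi'$ costs only a factor $p$.

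The coupling bound occupies the last two sections. Section \ref{sec7} reduces it to an average of products of Gauss sums over all generic representations of $G_n$, and Section \ref{sec8} finds square-root cancellation in this average.

\section{Reduction to the convexity length}\label{sec3}

For $X \geq \frac12$ put
\[ S_\chi(X,V) := \sum_m \frac{\lambda(m)\chi(m)}{\sqrt m}V\Big(\frac mX\Big), \qquad B := \max\Big(\frac{X}{p^{D/2}},\frac{p^{D/2}}{X}\Big). \]
Write $\|S(X,V)\|$ for the $\ell^2$-norm over the nonprincipal $\chi$.

\begin{proposition}\label{dyadic}
There is $\delta_0>0$ such that, for smooth $V$ supported in $[\frac12,2]$,
\[ \|S(X,V)\| \ll \|V\|_{C^A}B^Cp^{D/4-\delta_0}. \]
\end{proposition}

The proof occupies Sections \ref{sec4} to \ref{sec8}. For shorter sums we use a substitute for the large sieve.

\begin{lemma}\label{short}
If $V$ is supported in a fixed compact subset of $(0,\infty)$, then $\|S(X,V)\|^2 \ll \|V\|_\infty^2(X+p^{n^2/2+1+\eps})$.
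\end{lemma}
\begin{proof}
Let $\lambda_1,\lambda_2 \geq 0$ be the coefficients of $L(s,\pi\times\tilde\pi)$ and $L(s,\tau\times\tilde\tau)$. Cauchy's identity for Schur functions gives $|\lambda|^2 \leq \lambda_1\lambda_2$. By orthogonality and Cauchy--Schwarz,
\[ \|S(X,V)\|^2 \ll \|V\|_\infty^2\,\frac pX \sum_{m \asymp X}\lambda_1(m)\ \max_{p\nmid a}\sum_{\substack{m\asymp X\\ m\equiv a \bmod p}}\lambda_2(m). \]
The first sum is $O(X)$. Majorise the second smoothly and expand it in characters. The principal character gives $O(X/p)$. For $\chi\neq\chi_0$, the function $L(s,\tau\times\tilde\tau\otimes\chi)$ is entire of conductor $p^{n^2}$. Shifting to $\Re s=-\eps$ shows that the average over these $\chi$ is $O(p^{n^2/2+\eps})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{dyadic}]
Since $n\geq3$, we have $n^2/2+1\leq D/2-\frac12$. Use Lemma \ref{short} when $X\leq p^{D/2-\delta_0/2C}$, and Proposition \ref{dyadic} otherwise. For some $\delta_1>0$ this gives
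\begin{equation}\label{allX}
\|S(X,V)\| \ll \|V\|_{C^A}\,p^{D/4-\delta_1}\max(1,X/p^{D/2})^C.
\end{equation}
The same bound holds for $(\tilde\pi,\tilde\tau)$.

Fix the parity of $\chi$. The completed function $\Lambda(s,\chi)=p^{Ds/2}L_\infty(s)L(s,\chi)$ is entire and equals $\epsilon_\chi\tilde\Lambda(1-s,\bar\chi)$, where $|\epsilon_\chi|=1$. Choose a fixed nonzero polynomial $q$ such that $q(s)L_\infty(s)$ and $q(1-s)\tilde L_\infty(s)$ are holomorphic for $\Re s>0$. For $|\Re s-\frac12|\leq\eps$, the value $q(s)\Lambda(s,\chi)$ equals
\[ \frac1{2\pi i}\int_{(2)}\big(q(s+z)\Lambda(s+z,\chi)+\epsilon_\chi q(s-z)\tilde\Lambda(1-s+z,\bar\chi)\big)e^{z^2}\frac{dz}z. \]
Expand the Dirichlet series and split them smoothly into pieces $m\asymp X$. Move the contour to $\Re z=\eps$ if $X\leq p^{D/2}$, and to $\Re z=C+2$ otherwise. No poles are crossed. By \eqref{allX} and Stirling's formula,
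\[ |q(s)|\,\|(L(s,\chi))_\chi\| \ll (1+|s|)^Ap^{D/4-\delta_1+O(\eps)}. \]
We may choose $\eps$ so that $q$ has no zeros on the lines $\Re s=\frac12\pm\eps$. The maximum principle, applied on a fixed rectangle containing the zeros of $q$ between these lines, then removes the factor $|q(s)|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{periodic}]
Write $K=\sum_\chi\kappa_\chi\chi+K(0)1_{p\mid m}$, with $\sum|\kappa_\chi|^2\leq1$. The nonprincipal characters are handled by Mellin inversion on $\Re s=\frac12$, Cauchy--Schwarz and Theorem \ref{main}. The remaining Dirichlet series is
\[ L(s,\pi\times\tau)\big(K(0)+(\kappa_{\chi_0}-K(0))L_p(s,\pi\times\tau)^{-1}\big). \]
By unitarity, at most $D/2$ of the local parameters of $\pi\times\tau$ at $p$ have modulus greater than $1$, and each is at most $p^{1-2\eta}$. Hence $L_p^{-1}\ll p^{D/4-\eta D}$ on the critical line. This suffices, as we may assume $\delta\leq\eta D$.
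\end{proof}

\section{The sums as a period}\label{sec4}

Let $\boldsymbol\psi$ be the standard character of $\Q\backslash\A$, and define the character $\psi$ of $\F_p$ by $\psi(a):=\boldsymbol\psi_p(a/p)$. From Appendix \ref{appA} we use the space $\G_r$, the index $i_r$, the weights $w_\sigma$, and the isometry $R^*:\G_{r-1}\to\St_r$.

Put $\mathbf t_r:=\diag(p^{1-r},\dots,p^{-1},1)$, so that $\mathbf t_r=\diag(p^{-1}\mathbf t_{r-1},1)$. Give integral points volume $1$. Then $N\backslash N\mathbf t_rK_p$ has volume $\Delta_r^{-1}$, where $\Delta_r:=p^{(r^3-r)/6}$.

\begin{lemma}\label{local}
Let $\rho$ be a generic unitary unramified representation of $\GL_r(\Q_p)$, $r\geq2$, in its Whittaker model with the norm \textup{(B1)} of Appendix \ref{appB}. There is a $K_p$-equivariant linear map $a\mapsto W_a$ from $\St_r$ to $\rho^{K(p)}$ such that
\[ W_a(\mathbf t_rk)=a(k)\quad(k\in K_p),\qquad \|W_a\|^2=c_r\|a\|^2,\quad c_r:=\frac{w_{\St_r}}{\Delta_{r-1}i_{r-1}}. \]
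Suppose that $a$ is $(\St_{r-1}\otimes\chi)$-isotypic under $G_{r-1}$, with $\chi\neq1$. Then the restriction of $W_a$ to $\GL_{r-1}(\Q_p)$ is supported on $N\mathbf t_r\GL_{r-1}(\Z_p)$.
\end{lemma}
\begin{proof}
The representation $\rho$ is a full principal series. So $\rho^{K(p)}$ is the permutation representation of $G_r$ on flags, and it contains $\St_r$ once. Let $W$ be a $(\St_{r-1}\otimes\chi)$-isotypic vector in this copy. Nonzero such vectors exist, since $\St_r$ contains $\G_{r-1}$.

Let $\alpha$ be diagonal with $\alpha_r=1$. For $v\in N(\Z_p)$,
\[ W(\mathbf t_r\alpha v)=\boldsymbol\psi_p\Big(p^{-1}\sum_i\frac{\alpha_i}{\alpha_{i+1}}v_{i,i+1}\Big)W(\mathbf t_r\alpha). \]
Invariance under $K(p)$ shows that $W(\mathbf t_r\alpha)=0$ unless all $\alpha_i/\alpha_{i+1}$ lie in $\Z_p$.

Suppose that $\alpha_i/\alpha_{i+1}\in p\Z_p$ for some $i$. Then $W(\mathbf t_r\alpha)$ is unchanged if $W$ is averaged over the unipotent radical $U_i\subset G_r$ of type $(i,r-i)$. The average of $W$ over $U_i\cap G_{r-1}$ is $(\St_i\otimes\chi)$-isotypic under $G_i$, and hence so is the average over $U_i$. But $\St_r^{U_i}$ is $\St_i$-isotypic, so this average is zero.

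Thus $W(\mathbf t_r\alpha)=0$ unless all $\alpha_i$ are units. Applying this to the $G_{r-1}$-translates of $W$ gives the support statement. By (B1), the equivariant map $W\mapsto W(\mathbf t_r\,\cdot)\in\G_r$ is therefore nonzero, so it identifies our copy with $\St_r$. By Schur's lemma it multiplies norms by a constant. Taking $a=R^*f$ with $f\in\St_{r-1}\otimes\chi$, the support statement evaluates this constant.
\end{proof}

For a nontrivial character $\chi$ of $\F_p^\times$, define an isometry
\[ \iota_\chi:\St_n\to\St_{n+1},\qquad \iota_\chi a:=R^*(\chi(\det)\,a). \]
We have $h\,\iota_\chi a=\chi(\det h)\iota_\chi(ha)$ for $h\in G_n$, and distinct $\chi$ give orthogonal images.

We next choose the archimedean data. Fix a nonzero $W'_\infty$ in the $\overline{\boldsymbol\psi}$-Whittaker model of $\tau_\infty$. Fix a smooth $\beta\geq0$ on $N\backslash H(\R)$, compactly supported in $\det>0$, with $\beta W'_\infty\neq0$. For $t\in\R$, (B2) provides a Whittaker function $W_\infty$ for $\pi_\infty$ with
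\[ W_\infty(h)=\overline{W'_\infty(h)}\,\beta(h)|\det h|^{-it}\qquad(h\in H(\R)). \]
Each fixed Sobolev norm of $W_\infty$ is $O(T)$, where $T$ stands for $(1+|t|)^A$. Fix $\phi_0\geq0$ in $C_c^\infty(0,\infty)$ such that
\[ V_0(\xi):=\int_{N\backslash H(\R)}|W'_\infty(h)|^2\beta(h)\phi_0(\det h/\xi)\,dh \]
is positive on $[\frac12,2]$, and put $V_t(\xi):=V_0(\xi)\xi^{-it}$. By Mellin inversion applied to $V/V_0$, Proposition \ref{dyadic} will follow from
\begin{equation}\label{goal}
\Big|\sum_{\chi\neq\chi_0}\kappa_\chi S_\chi(X,V_t)\Big|\ll TB^Cp^{D/4-\delta_0}\qquad\text{whenever }\sum|\kappa_\chi|^2=1.
\end{equation}

For $a\in\St_{n+1}$, let $\varphi_a\in\pi$ have local Whittaker functions $W_\infty$ at infinity, $c_{n+1}^{-1/2}W_a$ at $p$, and the normalised spherical function elsewhere. For $a\in\St_n$, define $\Psi_a\in\tau$ in the same way from $W'_\infty$ and $c_n^{-1/2}\overline{W_a}$, where now $W_a$ comes from the complex conjugate of $\tau_p$.

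Let $(a_j)$ be an orthonormal basis of $\St_n$, which has dimension $d:=p^{n(n-1)/2}$. Define
\[ \Phi(g)[a]:=\varphi_a(g),\qquad \Psi(h):=d^{-1/2}\sum_j\Psi_{a_j}(h)a_j. \]
Thus $\Phi(g)$ is a linear functional on $\St_{n+1}$, and $\Psi(h)\in\St_n$. For $k\in K_p$ we have $\Phi(gk)[a]=\Phi(g)[ka]$ and $\Psi(hk)=k^{-1}\Psi(h)$.

Let $\boldsymbol\chi$ be the Hecke character attached to $\chi$. It restricts to $\bar\chi$ on $\Z_p^\times$ and satisfies $\boldsymbol\chi_p(p)=1$. Put $\phi(\xi):=\phi_0(\xi X/p^{D/2})\xi^{it}$ and
\[ b(h):=\phi(|\det h|)\sum_{\chi\neq\chi_0}\kappa_\chi\boldsymbol\chi(\det h)\,\iota_\chi\Psi(h),\qquad \mathcal P:=\int_{[H]}\Phi(h)[b(h)]\,dh. \]
Then $b(hk)=k^{-1}b(h)$ for $k\in H(\Z_p)$, and $\|b(h)\|=|\phi(|\det h|)|\,\|\Psi(h)\|$. By (B3), $\|b\|_{L^2([H])}\ll1$.

\begin{lemma}\label{unfold}
We have $|\mathcal P|\asymp|\sum_\chi\kappa_\chi S_\chi(X,V_t)|$.
\end{lemma}
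\begin{proof}
By definition,
\[ \mathcal P=d^{-1/2}\sum_\chi\kappa_\chi\sum_j\int_{[H]}\varphi_{\iota_\chi a_j}(h)\Psi_{a_j}(h)\boldsymbol\chi(\det h)\phi(|\det h|)\,dh. \]
Unfold each integral to $N(\A)\backslash H(\A)$, as in Rankin--Selberg theory \cite{Co}. The part on which the finite places other than $p$ give $|\det h|=1/m$ contributes $\lambda(m)\chi(m)m^{-1/2}$.

At $p$, Lemma \ref{local} restricts $h$ to $Np^{-1}\mathbf t_nK_p$, where $|\det h|_p=p^{D/2}$. Up to a fixed unimodular factor, the local integral is
\[ \frac1{\Delta_ni_n}\Big(\frac{w_{\St_{n+1}}}{c_{n+1}c_n}\Big)^{1/2}\sum_{k\in N_n\backslash G_n}|a_j(k)|^2=(\Delta_ni_nc_n)^{-1/2}=\frac{i_{n-1}^{1/2}}d. \]
Here we used $w_{\St_n}=d/i_n$ and $\Delta_n=d\Delta_{n-1}$.

The archimedean integral is $(p^{D/2}/m)^{it}V_0(m/X)$. Summing over the $d$ values of $j$, and noting that $i_{n-1}\asymp d$, gives the result.
\end{proof}

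\section{The contribution of the cusp}\label{sec5}

The functions $\|\Phi\|$, $\|\Psi\|$ and $\Phi[b]$ descend to $H(\Z)\backslash H(\R)$. Let $\mathcal Y$ be the part of this space on which $|\det h|$ lies in the support of $\phi$. Define
\[ \hgt(h):=\max_{0\neq y\in\Z^n}\frac{|\det h|^{1/n}}{|yh|}. \]
For $M\geq1$, the set $\{h\in\mathcal Y:\hgt(h)\leq M\}$ has a fundamental domain $\Omega\subset H(\R)$ of volume $O(1)$ on which $\|h^{\pm1}\|\ll(BM)^{O(1)}$.

For a nonzero row or column vector $v$ over $\F_p$, Appendix \ref{appA} defines a projection $Q_v$ on $\St_n$. Its complement has rank $O(d/p)$.

\begin{lemma}\label{cusp}
We have
\begin{equation}\label{tau-tail}
\int_{\mathcal Y}\|\Psi\|^2\hgt^n\ll p^\eps,\qquad \int_{\mathcal Y}\|\Phi\|^2\hgt^{1-n}\ll TB^Cp^{D/2+\eps}.
\end{equation}
If $v$ is an integer row or column vector with $0<|v|<p$, then
\begin{equation}\label{lower}
\int_\Omega\|(1-Q_v)\Psi\|^2\ll(BM|v|)^Cp^{-1+\eps}.
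\end{equation}
\end{lemma}
\begin{proof}
Let $E_y$ be either the identity for all $y$, or $1-Q_y$ for all $y$. Consider
\[ \int_{\mathcal Y}\ \sum_{y\in\Z^n\text{ primitive}}\|E_y\Psi(h)\|^2\Big(\frac{|\det h|}{|yh|^n}\Big)^{1+\eps}dh. \]
Since $Q_{yk}=k^{-1}Q_yk$, we may unfold the sum and apply the Iwasawa decomposition. This bounds the integral by a constant times
\[ \sup_{k\in\operatorname{O}(n)}\int_{P(\Q)\backslash P(\A)}\|E_{e_n^T}\Psi(gk)\|^2|\det g|^\eps\,dg. \]
Now $\|E_{e_n^T}\Psi\|^2=d^{-1}\sum_a|\Psi_a|^2$, where $a$ runs over an orthonormal basis of the range of $E_{e_n^T}$. By (B3) and (B4), the last integral is $O(p^{n^2\eps}\operatorname{rank}(E_{e_n^T})/d)$. This gives the first bound in \eqref{tau-tail}, and \eqref{lower} for row vectors. For column vectors, apply the same argument to the forms $h\mapsto\Psi_a(h^{-T})$ in $\tilde\tau$.

It remains to treat $\Phi$. Let $\partial$ run over the derivatives of order at most $n$ along $u(\R^n)$, acting on the right. Sobolev's inequality gives
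\[ \|\Phi(h)\|^2\ll\sum_\partial\int_{|x|\leq1}\|\partial\Phi(u(hx)h)\|^2dx\leq\mathcal N(h)\sum_\partial\int_{\R^n/\Z^n}\|\partial\Phi(u(x)h)\|^2dx, \]
where $\mathcal N(h):=|\det h|^{-1}\#\{x\in\Z^n:|h^{-1}x|\leq2\}$.

Let $m_1\leq\dots\leq m_n$ be the successive minima of $\Z^nh$, which is the dual of $h^{-1}\Z^n$. Then $\mathcal N(h)\ll\prod_i\max(1,m_i^{-1})$. This product is $O(|\det h|^{-1})$ if $m_n\leq1$, and at most $\max(1,m_1^{-1})^{n-1}$ otherwise. Hence $\mathcal N(h)\ll B^C\hgt(h)^{n-1}$ on $\mathcal Y$. Divide by $\hgt(h)^{n-1}$, integrate over $\mathcal Y$, and apply (B3) and (B4) to each of the $p^{D/2}$ components of $\partial\Phi$.
\end{proof}

Put $b':=b\,1_{\hgt\leq M}$, and let $\mathcal P'$ be the period formed with $b'$. By \eqref{tau-tail} and Cauchy--Schwarz,
\begin{equation}\label{trunc}
\|b-b'\|\ll p^\eps M^{-n/2},\qquad |\mathcal P-\mathcal P'|\ll TB^Cp^{D/4+\eps}M^{-1/2}.
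\end{equation}

\section{Amplification}\label{sec6}

The main local input is the following bound. We adopt the convention that $Q_0=1$.

\begin{proposition}\label{coeff}
Let $\gamma=\smat{*}{x}{y}{z}\in G_{n+1}$, with $z\in\F_p^\times$ and $(x,y)\neq(0,0)$. Let $\chi,\chi'$ be nontrivial, and let $a,a'\in\St_n$ satisfy $Q_ya=a$ and $Q_xa'=a'$. Then
\[ |\langle\gamma\,\iota_\chi a,\iota_{\chi'}a'\rangle|\ll_n p^{-n/2}\|a\|\|a'\|. \]
\end{proposition}

We prove this in Sections \ref{sec7} and \ref{sec8}. In the present section we use it to deduce \eqref{goal}. Let $L$ be a small power of $p$, to be chosen later.

\vspace*{6pt}
\emph{The amplifier.} For a prime $\ell$ and a dominant integer tuple $\mu$, let $T_\mu$ be the indicator function of $K_\ell\diag(\ell^\mu)K_\ell$ multiplied by $\ell^{-\frac12\sum_{i<j}|\mu_i-\mu_j|}$. We use this notation on both $G$ and $H$.

The Satake transform of $T_\mu$ is the Hall--Littlewood polynomial with parameter $1/\ell$ \cite[Ch.~V]{Mac}. Consequently, for bounded $\mu$, a product of two such operators is a linear combination of $O(1)$ others with bounded coefficients. Moreover, the eigenvalue of $T_\mu$ on $\tau$ is $O(\ell^{(1/2-\eta)\sum|\mu_i|})$.

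On $G$ we have
\[ T_{(1,0,\dots,0)}T_{(0,\dots,0,-1)}=T_{(1,0,\dots,0,-1)}+1+\ell^{-1}+\dots+\ell^{-n}. \]
So one of $T_{(1,0,\dots,0)}$ and $T_{(1,0,\dots,0,-1)}$ has an eigenvalue of modulus at least $\frac12$ on $\pi$. Let $T_\ell$ be that operator, multiplied by a phase which makes the eigenvalue positive. Put $\mathcal T:=\sum_{L\leq\ell\leq2L}T_\ell$. Its eigenvalue on $\pi$ is $\gg L/\log L$.

By (B5), we can write $W_\infty$ as a sum of two terms $\pi(f_\infty)W$. In each, $f_\infty\in C_c(G(\R))$ is fixed and supported near the identity, and $W$ is a fixed derivative of $W_\infty$. We treat each term separately. Let $\Phi_1$ be the analogue of $\Phi$ formed with $W$. By (B3), $\|\Phi_1\|_{L^2}\ll Tp^{D/4}$.

Let $f:=f_\infty\otimes1_{K_p}\otimes\mathcal T$, and define
\begin{align*}
\mathbf f(g)&:=\int_{Z(\A)}f(zg)\omega_\pi(z)\St_{n+1}((zg)_p)^{-1}dz,\\
\Theta(g)&:=\int_{[H]}\sum_{\gamma\in Z(\Q)\backslash G(\Q)}\mathbf f(h^{-1}\gamma g)b'(h)\,dh.
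\end{align*}
By unfolding, the contribution of our term to $\mathcal P'$, multiplied by the eigenvalue of $\mathcal T$, is $\int\Phi_1(g)[\Theta(g)]\,dg$ over $Z(\A)G(\Q)\backslash G(\A)$. Hence, taking the larger of the two norms $\|\Theta\|$,
\begin{equation}\label{cs}
|\mathcal P'|\ll Tp^{D/4+\eps}L^{-1}\|\Theta\|.
\end{equation}
Unfolding again,
\begin{equation}\label{geom}
\|\Theta\|^2=\iint_{[H]^2}\sum_{\gamma\in Z(\Q)\backslash G(\Q)}\langle\mathbf F(h^{-1}\gamma h')b'(h'),b'(h)\rangle\,dh\,dh',
\end{equation}
where
\[ \mathbf F(g):=\int_{Z(\A)}F(zg)\overline{\omega_\pi(z)}\St_{n+1}((zg)_p)\,dz,\qquad F(g):=\int\overline{f(g')}f(g^{-1}g')\,dg'. \]

\vspace*{6pt}
\emph{The terms with $\gamma\in H(\Q)$.} These unfold to the pairing of $b'$ with its image under the restriction of $\mathbf F$ to $H(\A)$. The factor at $p$ acts trivially on $b'$, and the factor at infinity is a bounded operator. So the contribution is $O(\|\mathcal Hb'\|)$, where $\mathcal H$ is the Hecke operator of $H$ coming from the other places.

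Consider a bounded $\mu$ on $G$, at a prime $\ell\neq p$. Integrating $T_\mu$ over the centre and restricting to $H$ gives a sum of $O(1)$ terms
\[ (\text{phase})\cdot\ell^{-\frac12\sum|\nu_i|}T_\nu. \]
Here $\nu$ is obtained by deleting one entry of $\mu$ and subtracting it from the remaining entries. In particular $\nu\neq0$ unless $\mu$ is central.

The operator $T_\nu$ acts on each summand of $b$ by the eigenvalue of $\tau$, a phase $\chi(\ell)^{\sum\nu_i}$, and a dilation of $\phi$. Thus $T_\mu$ multiplies the norm of $b$ by $O(1)$, and by $O(\ell^{-\eta})$ if $\mu$ is not central.

Now $\mathcal H$ is a sum over pairs $(\ell,\ell')$. Each pair with $\ell=\ell'$ contributes $O(1)$ to $\|\mathcal Hb\|$, and each other pair contributes $O(L^{-2\eta})$. Trivially $\|\mathcal H\|\ll L^C$. By \eqref{trunc},
\begin{equation}\label{diag}
\|\mathcal Hb'\|\ll L^{2-2\eta}+p^\eps L^CM^{-n/2}.
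\end{equation}

\vspace*{6pt}
\emph{The remaining terms.} In \eqref{geom} we may take $h,h'\in\Omega$. Scale $\gamma=\smat{*}{x}{y}{z}$ to be a primitive integer matrix.

The finite part of the support of $\mathbf F$ forces $\det\gamma$ to be prime to $p$ and of size $O(L^{C})$. The archimedean part forces the entries of $\gamma$ to be $O((BLM)^C)$. It also forces $z\neq0$, because $z$ is the corner entry of $h^{-1}\gamma h'$ and $f_\infty$ is supported near the identity. There are thus $O((BLM)^C)$ matrices, and for each of them $\mathbf F(h^{-1}\gamma h')$ is $O(L^C)$ times $\St_{n+1}(\gamma\bmod p)$.

Suppose that $BLM$ is less than a sufficiently small power of $p$. Then the nonzero entries of $\gamma$ remain nonzero modulo $p$, so Proposition \ref{coeff} applies. Split $\Psi(h')$ using $Q_y$ and $\Psi(h)$ using $Q_x$. Since $\sum|\kappa_\chi|\leq p^{1/2}$, we obtain
\begin{align*}
|\langle\gamma b(h'),b(h)\rangle|\ll{}&p^{1-n/2}\|\Psi(h')\|\|\Psi(h)\|+\|(1-Q_y)\Psi(h')\|\|\Psi(h)\|\\
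&+\|\Psi(h')\|\|(1-Q_x)\Psi(h)\|.
\end{align*}
By \eqref{lower}, and because $n\geq3$, these terms contribute $O((BLM)^Cp^{-1/2+\eps})$ to \eqref{geom}.

Combining this with \eqref{trunc}, \eqref{cs} and \eqref{diag} gives
\[ |\mathcal P|\ll TB^Cp^{D/4+\eps}\big(M^{-1/2}+L^{-\eta}+L^CM^{-n/4}+(LM)^Cp^{-1/4}\big). \]
Take $M=L^{2C+2}$ and $L=p^{\delta_2}$, with $\delta_2$ sufficiently small. By Lemma \ref{unfold}, this proves \eqref{goal} when $B\leq p^{\delta_2}$. When $B>p^{\delta_2}$, Lemma \ref{short} gives the bound $O(B^{1/2}p^{D/4})$, which is $O(B^{3/2}p^{D/4-\delta_2})$. So \eqref{goal}, and hence Proposition \ref{dyadic}, follows from Proposition \ref{coeff}.

\section{Matrix coefficients of the Steinberg representation}\label{sec7}

From now on all groups are finite, and we use Appendix \ref{appA} freely. Write $\sigma_\chi:=\St_n\otimes\chi\subset\G_n$.

In Proposition \ref{coeff}, factor $\gamma=z\,u(x/z)\,h\,\bar u(y/z)$ with $h\in G_n$. The centre acts trivially. Also $h\bar u(y)=\bar u(yh^{-1})h$ and $hQ_yh^{-1}=Q_{yh^{-1}}$, and $Q_v$ depends only on the line through $v$. After renaming, it therefore suffices to bound
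\begin{equation}\label{mc}
\langle\bar u(y)R^*f,\ u(x)R^*f'\rangle
\end{equation}
by $O(p^{-n/2})$, for unit vectors $f=Q_yf\in\sigma_\chi$ and $f'=Q_xf'\in\sigma_{\chi'}$.

\vspace*{6pt}
\emph{Step 1: two models.} Besides $R$, consider the $G_n$-equivariant map
\[ \tilde R:\St_{n+1}\to\G_n,\qquad\tilde RW(h):=w_{\St_{n+1}}^{-1/2}W\pmat01h0. \]
This is normalised restriction to $\{g:ge_{n+1}=e_1\}$, so $\tilde R\tilde R^*=1$ by \eqref{restrict}. Let $\mathsf m_x$ and $\mathsf m_y$ denote multiplication on $\G_n$ by $\psi(e_n^Thx)$ and $\psi(yh^{-1}e_1)$ respectively. Matrix multiplication shows that
\[ u(x)R^*=R^*\mathsf m_x,\qquad\bar u(y)\tilde R^*=\tilde R^*\mathsf m_y. \]

The operator $\tilde RR^*$ is a multiplier. It sends $j_0$ to $h\mapsto J_{\St_{n+1}}\smat01h0$, so its eigenvalue on $\sigma$ is $\Gamma(\St_{n+1},\sigma)$. On $\sigma_\chi$ this has modulus $1$ by (A4). Hence $R^*f$ is a unimodular multiple of $\tilde R^*f$, and \eqref{mc} has the same modulus as
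\begin{equation}\label{mc2}
\langle\mathsf m_yf,\ \tilde RR^*\mathsf m_xf'\rangle.
\end{equation}

\vspace*{6pt}
\emph{Step 2: removing the additive characters.}

\begin{lemma}\label{fe}
With $f,f'$ as above, we have
\begin{align*}
\mathsf m_xf'&=p^{n/2}\sum_\sigma\Gamma(\sigma,\sigma_{\chi'})P_\sigma1_xf'\qquad(x\neq0),\\
\mathsf m_yf&=p^{n/2}\sum_\sigma\Gamma(\sigma_\chi,\sigma)P_\sigma1_yf\qquad(y\neq0).
\end{align*}
\end{lemma}
\begin{proof}
By equivariance we may take $x=e_1$. Both sides of the first identity commute with the stabiliser of $e_1$. This group acts irreducibly on $Q_{e_1}\sigma_{\chi'}$, which contains $J_{\sigma_{\chi'}}$. So it is enough to check the identity for $f'=J_{\sigma_{\chi'}}$.

In that case $1_xf'=j_0$, and the left side is the Bessel-type function $\psi(h_{n1})J_{\sigma_{\chi'}}(h)$. Its inner product with $J_\sigma$ is $p^{n/2}\Gamma(\sigma,\sigma_{\chi'})$, as one sees by substituting $h^{-1}$ for $h$. The identity now follows from \eqref{expand}. The second identity is proved in the same way, with $y=e_n^T$.
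\end{proof}

By \eqref{restrict}, the operators $1_x$ and $1_y$ have norm $O(p^{-n/2})$ on $\sigma_\chi$ and on $\sigma_{\chi'}$. If $y=0$, then \eqref{mc2} and Lemma \ref{fe} bound \eqref{mc} by $p^{n/2}|\langle1_xf,1_xf'\rangle|\ll p^{-n/2}$, as required. The case $x=0$ is the same, since $\tilde RR^*$ is unimodular on $\sigma_{\chi'}$.

If $x,y\neq0$, then \eqref{mc2} equals $p^n\langle1_yf,\E1_xf'\rangle$, where $\E$ is the multiplier with eigenvalues
\begin{equation}\label{eps}
\epsilon(\sigma):=\overline{\Gamma(\sigma_\chi,\sigma)}\ \Gamma(\St_{n+1},\sigma)\ \Gamma(\sigma,\sigma_{\chi'}).
\end{equation}
It remains to prove that $\|1_y\E1_x\|\ll p^{-n/2}$.

\vspace*{6pt}
\emph{Step 3: diagonalising $1_y\E1_x$.}

\begin{lemma}\label{compress}
Let $\E=\sum_\sigma\epsilon(\sigma)P_\sigma$ be any multiplier on $\G_n$, and let $x,y\neq0$. Then
\[ \|1_y\E1_x\|\leq\max_{c,r,\rho}\Big|\sum_\sigma w_\sigma\epsilon(\sigma)\omega_\sigma(c)\overline{\Gamma(\sigma,\rho)}\Big|. \]
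The maximum is over $c\in\F_p^\times$, $0\leq r<n$ and generic representations $\rho$ of $G_r$. When $r=0$ we read $\Gamma(\sigma,\rho)$ as $1$.
\end{lemma}
\begin{proof}
The kernel of $1_y\E1_x$ is $J(h'h^{-1})$, where $J:=\sum w_\sigma\epsilon(\sigma)J_\sigma$, $hx=e_1$ and $e_n^Th'=y$. The matrix $h'h^{-1}$ has last row $yh^{-1}$ and first column $h'x$.

By (A2), the kernel vanishes unless $h'h^{-1}\in N\mathbf w[G_r]N$ for some $k+r=n$ with $k\geq1$ and some $c\in\F_p^\times$, where
\[ \mathbf w:=\pmat0{I_r}{cI_k}0,\qquad[g]:=\diag(I_k,g). \]
When this happens, the first nonzero entry of $yh^{-1}$ is $c$, in position $k$, and the last nonzero entry of $h'x$ is $c$, in position $r+1$. So $(k,c)$ is determined by $h$ alone, and also by $h'$ alone. The operator is therefore an orthogonal direct sum of blocks indexed by $(k,c)$.

Fix a nonempty block $\mathcal O$. After a right translation, we may assume that $x=e_1$ and $y=ce_k^T$. Let $\Sigma$ be the common stabiliser of $x$ and $y$, and put $N_\Sigma:=N\cap\Sigma$. Row operations show that $h$ ranges over $N\Sigma$ and $h'$ ranges over $N\mathbf w\Sigma$. We may thus identify the domain of $\mathcal O$ with the space of left $(N_\Sigma,\psi)$-equivariant functions $\xi$ on $\Sigma$. Then
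\begin{equation}\label{block}
\mathcal O\xi(\mathbf wq)=\sum_{q'\in N_\Sigma\backslash\Sigma}J(\mathbf wq'^{-1})\xi(q'q)\qquad(q\in\Sigma).
\end{equation}

The group $N_\Sigma$ is the semidirect product of $[N_r]$ with a subgroup which $[G_r]$ normalises, preserving $\psi$ on it. Hence any Bessel-type function $j$ on $G_r$ acts on the domain by
\[ \mathcal M(j)\xi(q):=\sum_{g\in N_r\backslash G_r}j(g^{-1})\xi([g]q). \]
On each function $g\mapsto\xi([g]q)$ in $\G_r$, this is the multiplier with eigenvalues $\langle j,J_\rho\rangle$. So $\mathcal M(j)$ is a normal operator whose eigenvalues are among these numbers.

Consider a nonzero term of \eqref{block}, and write $\mathbf wq'^{-1}=n_1\mathbf w[g]^{-1}n_2$ with $n_1,n_2\in N$. Comparing last rows gives $n_2\in N_\Sigma$. Comparing first columns gives $n_1e_{r+1}=e_{r+1}$. Therefore
\[ \mathbf w^{-1}n_1\mathbf w\in U'\diag(N_k,N_r),\qquad U':=\Big\{\pmat{I_k}0Y{I_r}:Ye_1=0\Big\}. \]
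It follows that $q'\in N_\Sigma[g]v$ for unique $g\in N_r\backslash G_r$ and $v\in U'$. Since $\mathbf wU'\mathbf w^{-1}$ is a subgroup of $N$ on which $\psi$ is trivial, \eqref{block} becomes
\[ \mathcal O=\mathcal I\,\mathcal M(j),\qquad j(g):=J(\mathbf w[g]),\qquad\mathcal I\xi(\mathbf wq):=\sum_{v\in U'}\xi(vq). \]
The operator $\mathcal I$ does not depend on $\E$.

We have $J_\sigma(\mathbf w[g])=\omega_\sigma(c)\overline{J_\sigma\smat0{I_k}{cg^{-1}}0}$. Substituting $cg^{-1}$ for $g$ in the definition of $\Gamma$ gives
\begin{equation}\label{jhat}
|\langle j,J_\rho\rangle|=p^{-r(k-1)/2}\Big|\sum_\sigma w_\sigma\epsilon(\sigma)\omega_\sigma(c)\overline{\Gamma(\sigma,\rho)}\Big|.
\end{equation}
To bound $\mathcal I$, apply all this with $\E=P_{\sigma_0}$ for a cuspidal $\sigma_0$. By (A4), $|\Gamma(\sigma_0,\rho)|=1$ for all $\rho$, so $\mathcal M(j)$ is $p^{-r(k-1)/2}w_{\sigma_0}$ times a unitary operator. By \eqref{restrict}, $\|\mathcal O\|\leq w_{\sigma_0}$. Hence $\|\mathcal I\|\leq p^{r(k-1)/2}$. Together with \eqref{jhat}, this proves the lemma.
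\end{proof}

\section{Averages of products of Gauss sums}\label{sec8}

By Section \ref{sec7}, the following statement implies Proposition \ref{coeff}.

\begin{proposition}\label{gauss}
Let $\epsilon$ be given by \eqref{eps}, with $\chi,\chi'$ nontrivial. For all $c,r,\rho$ as in Lemma \ref{compress},
\[ \sum_\sigma w_\sigma\epsilon(\sigma)\omega_\sigma(c)\overline{\Gamma(\sigma,\rho)}\ll_n p^{-n/2}. \]
\end{proposition}
\begin{proof}
Let $\beta_1,\beta_2,\dots$ be the cuspidal support of $\rho$. Apply (A4), noting that complex conjugation inverts the characters in a Gauss sum, up to their values at $-1$. We find that $\epsilon(\sigma)\omega_\sigma(c)\overline{\Gamma(\sigma,\rho)}$ is a unimodular constant times $\prod_\theta F(\theta)$. The product is over the cuspidal support of $\sigma$, with multiplicity, and
\[ F(\theta):=\zeta_{\deg\theta}\,\theta(c')\ \g(\theta,1)^{n+1}\prod_j\g(\theta,\bar\beta_j)\ \cdot\ \overline{\g(\theta,\bar\chi)^n\,\g(\theta,\bar\chi')^n}. \]
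Here $c'=\pm c$, and the unimodular numbers $\zeta_k$ do not depend on $\sigma$. In particular $|F|\leq1$.

Fix $k\leq n$ and put $E:=\F_{p^k}$. The formula for $F$ makes sense for every character $\theta$ of $E^\times$. We claim that
\begin{equation}\label{hyper}
\sum_\theta F(\theta)\ll_n|E|^{1/2}.
\end{equation}
In the notation of (A5), the product of the unconjugated Gauss sums is $|E|^{-1/2}\sum_{a\in E^\times}\theta(a)\mathrm{Kl}_1(a)$. Here $\mathrm{Kl}_1$ belongs to the algebra $E^{n+1}\times\prod_j(E\otimes\F_{p^{\deg\beta_j}})$, with a character that is trivial on the first $n+1$ factors. The conjugated product arises in the same way from a sum $\mathrm{Kl}_2$ on $E^{2n}$, whose characters are $\bar\chi$ and $\bar\chi'$ composed with the norm. By orthogonality,
\[ \Big|\sum_\theta F(\theta)\Big|\leq\Big|\sum_{a\in E^\times}\mathrm{Kl}_1(a)\overline{\mathrm{Kl}_2(c'a)}\Big|. \]
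The trivial character occurs in the local monodromy at $0$ of the first sheaf, but not of the second. The two sheaves are therefore not geometrically isomorphic, even after dilation by $c'$. Now (A5) gives \eqref{hyper}.

Only $O(p^{k/2})$ characters of $E^\times$ fail to be regular. So the bound \eqref{hyper} also holds for the sum over Frobenius orbits of degree exactly $k$.

By (A1), the sum in the proposition is, up to a phase, the coefficient of $z^n$ in
\[ \prod_{\theta}\Big(\sum_{s\geq0}w(p^{\deg\theta},s)F(\theta)^sz^{s\deg\theta}\Big), \]
where $\theta$ runs over the orbits of degree at most $n$. We have $w(q,1)=(q-1)^{-1}$ and $w(q,s)\ll_s q^{-s}$. For $k\leq n$, the coefficient of $z^k$ in the logarithm of the product is therefore
\[ \frac1{p^k-1}\sum_{\deg\theta=k}F(\theta)+O_n\Big(\sum_{l\mid k,\ l<k}p^{l}p^{-k}\Big)\ll_n p^{-k/2}. \]
Exponentiating, the coefficient of $z^n$ is $O_n(p^{-n/2})$.
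\end{proof}

This proves Proposition \ref{coeff}, and with it Theorem \ref{main} and Corollary \ref{periodic}.

\appendix

\section{Facts about \texorpdfstring{$\GL_r(\F_p)$}{GL(r,Fp)}}\label{appA}

Let $N_r\subset G_r$ be the upper unipotent group, with character $\psi(v):=\psi(\sum v_{i,i+1})$. Put $i_r:=[G_r:N_r]=\prod_{j\leq r}(p^j-1)$. Let $\G_r$ be the space of functions on $G_r$ with $f(vg)=\psi(v)f(g)$ for $v\in N_r$, with norm $\|f\|^2:=\sum_{N_r\backslash G_r}|f|^2$. The group $G_r$ acts by right translation.

A function is of \emph{Bessel type} if it transforms by $\psi$ on both sides. An example is $j_0$, which equals $\psi$ on $N_r$ and vanishes elsewhere. For (A1) to (A3), see \cite{Ge} and \cite[\S 2]{Ze}.

\vspace*{6pt}
(A1) The space $\G_r$ is the direct sum of the generic irreducible representations $\sigma$, each occurring once. We identify $\sigma$ with its copy and write $P_\sigma$ for the projection onto it. A \emph{multiplier} is an operator $\sum\epsilon(\sigma)P_\sigma$.

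The $\sigma$ are parametrised by their cuspidal supports. These are the multisets of total degree $r$ of Frobenius orbits of regular characters $\theta$ of $\F_{p^k}^\times$, where $\deg\theta:=k$. The support of $\St_r\otimes\chi$ is $r$ copies of $\chi$. If $\theta$ occurs $s_\theta$ times, then the central character is $\omega_\sigma(c)=\prod\theta(c)^{s_\theta}$, and
\[ w_\sigma:=\frac{\dim\sigma}{i_r}=\prod_\theta w(p^{\deg\theta},s_\theta),\qquad w(q,s):=\frac{q^{s(s-1)/2}}{\prod_{j\leq s}(q^j-1)}. \]
In particular $w_\sigma\asymp p^{-r}$.

\vspace*{6pt}
(A2) Each $\sigma$ contains a unique Bessel-type function $J_\sigma$ with $J_\sigma(1)=1$. It satisfies $J_\sigma(g^{-1})=\overline{J_\sigma(g)}$. It is supported on double cosets $N_rgN_r$ with $g$ block antidiagonal and all blocks scalar. The kernel of $P_\sigma$ on $N_r\backslash G_r$ is $w_\sigma J_\sigma(h'h^{-1})$. Every Bessel-type function $j$ has the expansion
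\begin{equation}\label{expand}
j=\sum_\sigma\langle j,J_\sigma\rangle P_\sigma j_0=\sum_\sigma w_\sigma\langle j,J_\sigma\rangle J_\sigma.
\end{equation}

\vspace*{6pt}
(A3) For a row vector $y\neq0$, let $1_y$ be multiplication by the indicator of $\{h:e_r^Th=y\}$. For a column vector $x\neq0$, let $1_x$ be multiplication by the indicator of $\{h:hx=e_1\}$. In either case, the stabiliser of the vector $v$ acts irreducibly on $1_v\G_r$, which has dimension $i_{r-1}$.

\vspace*{6pt}
We record some consequences. By the support statement in (A2), $J_\sigma$ agrees with $j_0$ on the stabilisers of $e_1$ and $e_r^T$. Hence
\begin{equation}\label{restrict}
1_vP_\sigma1_v=w_\sigma1_v.
\end{equation}
So $Q_v:=w_\sigma^{-1}P_\sigma1_vP_\sigma$ is an orthogonal projection on $\sigma$, of rank $i_{r-1}$, and the stabiliser of $v$ acts irreducibly on its range. It depends only on the line through $v$, and it commutes with twisting by $\chi(\det)$. For $\St_r$ its corank is $O(p^{-1}\dim\St_r)$.

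It also follows from \eqref{restrict} that the map
\[ R:\St_r\to\G_{r-1},\qquad RW(h):=w_{\St_r}^{-1/2}W(\diag(h,1)), \]
satisfies $RR^*=1$ and $R^*j_0=w_{\St_r}^{1/2}J_{\St_r}$.

\vspace*{6pt}
(A4) For generic representations $\sigma$ of $G_r$ and $\rho$ of $G_s$, put
\begin{align*}
\Gamma(\sigma,\rho)&:=p^{s(r-s-1)/2}\sum_{g\in N_s\backslash G_s}J_\sigma\pmat0{I_{r-s}}g0\overline{J_\rho(g)}&&(s<r),\\
\Gamma(\sigma,\rho)&:=p^{-r/2}\sum_{g\in N_r\backslash G_r}J_\sigma(g)\overline{J_\rho(g)}\,\psi((g^{-1})_{r1})&&(s=r).
\end{align*}
For characters $\theta$ of $E^\times$ and $\beta$ of $E'^\times$, where $E,E'$ are finite extensions of $\F_p$, put
\[ \g(\theta,\beta):=|E\otimes E'|^{-1/2}\sum_{a\in(E\otimes E')^\times}\theta(\mathrm N_Ea)\beta(\mathrm N_{E'}a)\psi(\operatorname{Tr}a), \]
where $\mathrm N_E$ and $\mathrm N_{E'}$ are the norms to $E$ and $E'$. If $\sigma$ and $\rho$ have cuspidal supports $(\theta_i)$ and $(\beta_j)$, then
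\[ \Gamma(\sigma,\rho)=\omega_\sigma(-1)^{e}\,\omega_\rho(-1)^{e'}\prod_{i,j}\big(\pm\g(\bar\theta_i,\beta_j)\big). \]
Here $e,e'$ depend only on $r,s$, and each sign depends only on $\deg\theta_i$ and $\deg\beta_j$. This holds for all generic $\sigma,\rho$, whether or not their supports meet. It combines the cuspidal case \cite{YZ} with multiplicativity and the Bessel formulae \cite[Theorems 3.9 and 3.14]{SZ}; see \cite[\S 2]{Ze}. In particular $|\Gamma(\sigma,\rho)|\leq1$, with equality when the supports are disjoint.

\vspace*{6pt}
(A5) Let $E$ be a finite extension of $\F_p$, let $\mathcal A$ be an \'etale $E$-algebra of degree $k\geq1$, and let $\alpha$ be a character of $\mathcal A^\times$. Put
\[ \mathrm{Kl}(a):=|E|^{-(k-1)/2}\sum_{\mathrm Nv=a}\alpha(v)\psi(\operatorname{Tr}v)\qquad(a\in E^\times). \]
Up to a constant sign, this is the trace function of a geometrically irreducible lisse sheaf on $\mathbf G_m$ of rank $k$, pure of weight $0$. The sheaf has Swan conductor $1$ at $\infty$. It is tame at $0$, where the characters of its local monodromy are the $k$ geometric components of $\alpha$. See \cite[Theorems 4.1.1 and 7.4.1, and \S\S 8.8.4--8.8.7]{Ka}.

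By Deligne's theorem \cite{De} and the Euler--Poincar\'e formula, two such sheaves, or dilates of them, which are not geometrically isomorphic have correlation $O(|E|^{1/2})$. The constant depends only on their ranks.

\section{Facts about Whittaker functions}\label{appB}

(B1) Let $\rho$ be a generic unitary representation of $\GL_r(\Q_p)$. Restriction of Whittaker functions to $\GL_{r-1}(\Q_p)$ is injective, and
\[ \|W\|^2:=\int_{N\backslash\GL_{r-1}(\Q_p)}|W|^2 \]
is an invariant norm \cite{Be}.

\vspace*{6pt}
(B2) For a generic unitary representation of $\GL_r(\R)$, every smooth $(N,\boldsymbol\psi)$-equivariant function on $\GL_{r-1}(\R)$ with compact support modulo $N$ is the restriction of a unique Whittaker function. The latter depends continuously on the former \cite[Proposition 5]{Ja}.

\vspace*{6pt}
Now let $\rho$ be a fixed unitary cuspidal representation of $\GL_r$, unramified at the finite places. Let $\varphi\in\rho$ have Whittaker function $W_\infty\otimes W_p\otimes\bigotimes_{\ell\neq p}W_\ell^\circ$, where $W_p$ is fixed by $K(p)$ and $W_\ell^\circ$ is the normalised spherical function. We use the formula \cite{JS}
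\begin{equation}\label{js}
\int_{N\backslash\GL_{r-1}(\Q_\ell)}|W_\ell^\circ|^2|\det|^{s-1}=\frac{L_\ell(s,\rho\times\tilde\rho)}{\zeta_\ell(rs)}.
\end{equation}

(B3) We have $\|\varphi\|_{L^2}\asymp\|W_\infty\|\|W_p\|$, where $\|W_\infty\|$ is a fixed invariant norm. Indeed, invariant norms are unique up to scaling, and $\|W_p^\circ\|\asymp1$ by \eqref{js} and \cite{LRS}.

\vspace*{6pt}
(B4) Give $P$ its right Haar measure. For $\eps>0$ and a suitable Sobolev norm $\mathcal S$,
\[ \int_{P(\Q)\backslash P(\A)}|\varphi(g)|^2|\det g|^\eps dg\ll p^{r^2\eps}\mathcal S(W_\infty)^2\|W_p\|^2. \]
To see this, unfold the left side by the Fourier expansion to $\int|W|^2|\det|^\eps$ over $N(\A)\backslash\GL_{r-1}(\A)$. By \eqref{js}, the places $\ell\neq p$ contribute $O_\eps(1)$. The archimedean integral converges and is continuous in $W_\infty$ \cite{JS}. At $p$, invariance under $K(p)$ confines the support to $|\det|_p\leq p^{r(r-1)/2}$, as in the proof of Lemma \ref{local}.

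\vspace*{6pt}
(B5) For any neighbourhood of the identity in $G(\R)$, there are continuous functions $f_1,f_2$, compactly supported in it, and a fixed invariant differential operator $\mathcal D$ such that $W=\pi(f_1)\mathcal DW+\pi(f_2)W$ for all smooth vectors $W$. This is the parametrix identity of \cite[\S 4]{Ar}.

\end{document}
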